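\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}


\begin{document}

\title{Exponential Fermi acceleration in a billiard with an oscillating bar: the non-resonant case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rectangular billiard with an oscillating bar introduced by Shah, Turaev and Rom-Kedar, who predicted exponential growth of the energy when the horizontal motion is not in resonance with the bar. We prove that, for almost every horizontal speed and almost every smooth periodic motion of the bar, all initial conditions outside a set of finite measure are accelerated exponentially, at an explicit rate. The proof compares the billiard with a Markov process on the graph that parametrizes the ergodic components of the fast motion.
\end{abstract}

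\section{Introduction} \label{intro}

Consider a particle in the rectangle $[0,L] \times [0,1]$ that is reflected elastically from the sides and from a horizontal bar. The bar has length $L_0 < L$, is centered horizontally, and is located at the height $f(t) \in (0,1)$, where $f$ is smooth and $1$-periodic. The horizontal speed $u$ of the particle is conserved. Thus the particle arrives at the bar at time intervals $\alpha = L/u$ and then spends the time $s = L_0/u$ below or above it. We are interested in the vertical speed $v(t)$ as $t \rightarrow \infty$.

If the particle always stayed on one side of the bar, this would be the Fermi-Ulam model, in which the speed is bounded for sufficiently smooth $f$ (see \cite{LL}). In our system, the particle chooses a side again and again. Let $f_1 = f$ and $f_2 = 1-f$ be the widths of the two chambers. The product of the speed and the width is an adiabatic invariant, so a passage through the $i$-th chamber that starts at time $t$ multiplies a large speed by about $f_i(t)/f_i(t+s)$. Suppose that the chambers are chosen independently, with probabilities $f_i(t)$, and that $\alpha$ is irrational. Then we should expect that
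\begin{equation} \label{rate}
\lim_{t \rightarrow \infty} \frac{\ln v(t)}{t} = \frac{\lambda}{\alpha},~~~{\rm where}~~~
\lambda = \lambda(f) = \int_0^1 \sum_{i=1}^2 f_i(t) \ln \frac{f_i(t)}{f_i(t+s)} \, dt.
\end{equation}
The integrand is a relative entropy, so $\lambda > 0$ unless $f(t+s) \equiv f(t)$.

The billiard and this random model are due to Shah, Turaev and Rom-Kedar \cite{STR}, who predicted exponential growth of the energy and confirmed it numerically in the non-resonant case. The heuristic theory was developed further in \cite{GRST}, \cite{GRT}, \cite{Lie}. The rigorous results for such billiards concern the $1:1$ resonance, when the particle always meets the bar in the same phase. Zhou \cite{Zh} considered two moving slits, arranged so that a fast particle gets trapped on an accelerating route. She showed that the non-accelerating initial conditions then have finite measure. Karagulyan and Zhou \cite{KZ} considered one slit, where the route keeps changing. They found a set of infinite measure of exponentially escaping orbits, with a lower bound on the rate, assuming that $|\dot f|$ is large at the moments of entry and exit. This assumption makes the system uniformly hyperbolic. It has no analogue in the non-resonant case, where the phases of entry are dense in the circle and come arbitrarily close to the critical points of $f$. To our knowledge, exponential acceleration on a set of positive measure has not been proved in that case for any~$f$.

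We prove (Theorem~\ref{main}) that, {\it for almost every $u$ and almost every $f$, formula (\ref{rate}) holds for all initial conditions outside a set of finite Lebesgue measure.} In particular, almost every orbit whose speed tends to infinity obeys (\ref{rate}). No hyperbolicity is assumed, and the amplitude of the oscillations is arbitrary. ``Almost every $f$'' refers to random Fourier series centered at an arbitrary function $f^0$. The random part may be arbitrarily small and may belong to any Gevrey class of order greater than one. Once $f$ is chosen, the system is deterministic and periodically forced; there is no noise. Our theorem does not decide the question for a prescribed $f$, such as a pure cosine.

The starting point is the idea of Freidlin and Koralov \cite{FK}: when the set of ergodic invariant measures of a fast motion bifurcates, the slow motion should be viewed as a Markov process on the graph formed by these measures, with random branching at the vertices. In \cite{FK}, the fast motion is a Markov chain and the time interval is finite. Here, both the randomness of the branching and the passage to infinite time need different arguments. We perturb $f$ slightly near each of the moments of entry and exit, and show that a particle with speed above $W$ follows the process on the graph for a number of passages that is much larger than $\ln W$. (Perturbations by interpolating polynomials along an orbit were used, for a different purpose, by Kaloshin and Hunt \cite{KH}.) The resulting probabilities of large deviations are smaller than any power of $1/W$. This is small enough to cover the whole future of an orbit using only the invariance of the Liouville measure.

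\section{The fast-slow system} \label{fssy}

In this section, we define the dynamics and describe it at high speed. Only the numbers $0 < s < \alpha$ will matter. Thus everything applies also to a bar attached to a side of the rectangle, as in \cite{KZ}, with $\alpha = 2L/u$ and $s = 2L_0/u$.

Let $\|\cdot\|$ be the distance to the nearest integer. We call $u$ {\it non-resonant} if for each $\gamma > 0$ there is $c > 0$ such that
\begin{equation} \label{dioph}
\|k \alpha + j s\| \geq c (1+|k|)^{-1-\gamma},~~~k \in \mathbb{Z},~~j \in \{0,1\},~~(k,j) \neq (0,0).
\end{equation}
The numbers $k\alpha + js$ are multiples of $1/u$ with coefficients bounded away from zero. Therefore, by the Borel-Cantelli lemma, almost every $u$ is non-resonant. We fix such a $u$.

Let $\mathbb{T} = \mathbb{R}/\mathbb{Z}$. Put $e_k(t) = \cos 2\pi k t$ for $k \geq 0$ and $e_k(t) = \sin 2 \pi k t$ for $k < 0$. Fix $f^0 \in C^3(\mathbb{T})$ and numbers $\sigma_k$ such that
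\begin{equation} \label{sigma}
\sum_{k \in \mathbb{Z}} |k|^3 \sigma_k < \infty,~~~~~\sigma_k \geq c \exp(-|k|^\beta)~~~{\rm for~some}~c > 0,~\beta \in (0,1).
\end{equation}
Let $\nu$ be the distribution on $C^3(\mathbb{T})$ of $f^0 + \sum_k \sigma_k \zeta_k e_k$, where $\zeta_k$ are independent random variables with the density $\frac{1}{2} e^{-|x|}$. The logarithm of this density is Lipschitz. Hence, for each trigonometric polynomial $h = \sum_k h_k e_k$ and each Borel set $\mathcal{B}$,
\begin{equation} \label{quasi}
\nu(\mathcal{B}) \leq \exp\Big(\sum_k |h_k|/\sigma_k\Big) \, \nu\{f: f + h \in \mathcal{B}\}.
\end{equation}
For $R \geq 2$, let $\mathcal{F}_R$ be the set of $f \in C^3(\mathbb{T})$ such that $1/R \leq f \leq 1 - 1/R$ and the first three derivatives of $f$ are bounded by $R$. Positive constants $C$, $c$, and those implicit in $O(\cdot)$ may depend on $R$ and on the other fixed parameters, but not on $f \in \mathcal{F}_R$, the initial condition, or the number of passages.

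Let $f \in \mathcal{F}_R$. At the moment $\tau$ when the particle arrives at the bar, we record $z = (\tau, x, \dot{x}) \in X = \mathbb{T} \times [0,1] \times \mathbb{R}$, where $x$ is the height of the particle. Let $F: X \rightarrow X$ be the map to the next arrival, and let $m$ be the Lebesgue measure on $X$. We write $v(z) = |\dot{x}|$ and $v_k = v(F^k z)$. The moments of entry and exit are
\[
t_{2k} = \tau + k \alpha,~~~~t_{2k+1} = t_{2k} + s.
\]
The {\it itinerary} of $z$ is the sequence $\omega_0, \omega_1, ...$, where $\omega_k = 1$ if the $k$-th passage is below the bar and $\omega_k = 2$ if it is above. On $[t_j, t_{j+1}]$, the particle moves in a chamber of width $l_j(t)$, where $l_{2k} = f_{\omega_k}$ and $l_{2k+1} \equiv 1$.

Inside a chamber of width $l(t)$, we use the classical change of variables that stops the wall. Measure $x$ from the ceiling in the upper chamber and from the floor otherwise, and put $y = x/l$, $p = l \dot{x} - \dot{l} x$. This change preserves the area. Between collisions,
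\[
\dot{y} = p/l^2,~~~~\dot{p} = - l \ddot{l} y,
\]
while at $y = 0$ and $y = 1$ the variable $p$ changes sign. Thus the flow preserves the area and $|p|$ is Lipschitz in time. In particular, $1 + v(t)$ changes at most by a constant factor on a time interval of length $\alpha$.

We discard the trajectories that meet an end of the bar, and those that reach a wall with $p = 0$, which is the only way for collisions to be tangential or to accumulate. The former clearly form a null set. Each of the latter stays in a set of area $O(\Delta^3)$ during the time $\Delta$ before reaching the wall. Sampling at $O(1/\Delta)$ moments per passage and letting $\Delta \downarrow 0$, we see that they also form a null set. On the rest of $X$, the map $F$ is invertible and preserves $m$.

Let $S: \mathbb{R} \rightarrow [-1,1)$ be defined by $S(\varphi) = \varphi~({\rm mod}~2)$. For a fast particle, introduce the action $J = |p|$ and the continuously varying angle $\varphi \in \mathbb{R}$ with $S(\varphi) = y \, {\rm sign}\, p$. Then
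\begin{equation} \label{ode}
\dot{\varphi} = J/l^2,~~~~\dot{J} = - l \ddot{l} S(\varphi),~~~~|\dot{x}| = J/l + \dot{l} S(\varphi).
\end{equation}
When two solutions are compared, $\delta$ will denote the difference between the corresponding quantities. The next lemma is a form of the adiabatic invariance of $J$. Related normal forms can be found in \cite{DD}, \cite{Zh}; we also need to control the dependence on $l$.

\begin{lemma} \label{adiab}
Let $l \in \mathcal{F}_R \cup \{1\}$, $0 < t'' - t' \leq \alpha$, and $T = \int_{t'}^{t''} l^{-2} dt$. If a solution of (\ref{ode}) starts at time $t'$ at $(\varphi, J)$ with $J$ sufficiently large, then
\[
\varphi(t'') = \varphi + T J + A,~~~~J(t'') = J + B,~~~~|A| + |B| \leq C.
\]
For two triples $(l, \varphi, J)$ whose values of $J$ differ at most by a factor of two,
\[
|\delta A| + |\delta B| \leq C \Big( \|\delta l\|_{C^3} + \frac{|\delta \varphi| + |\delta J|}{J} \Big).
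\]
\end{lemma}
\proof
Put $B(t) = J(t) - J$. Then $B(t)$ is bounded, $B = B(t'')$, and $A = \int_{t'}^{t''} B(t) l^{-2} dt$. So it is enough to estimate $\delta B(t)$. Let $U = l^3 \ddot{l}$ and $I(t) = (J^2(t) + U(t) S^2(\varphi(t)))^{1/2}$. The function $S^2$ is Lipschitz, and (\ref{ode}) gives
\[
\dot{\varphi} = \frac{I + G_1}{l^2},~~~\dot{I} = G_2,~~~{\rm where}~~~
G_1 = \sqrt{I^2 - U S^2(\varphi)} - I,~~~G_2 = \frac{\dot{U} S^2(\varphi)}{2I}.
\]
For $I \in [J/4, 4J]$, the functions $G_1$ and $G_2$ are bounded by $C/J$ and are Lipschitz in $\varphi$, $I$, and $l \in C^3$, with the constant $C/J$. By the Gronwall inequality,
\[
|\delta \varphi(t)| + |\delta I(t)| \leq C (|\delta \varphi| + |\delta J| + J \|\delta l\|_{C^3}).
\]
Therefore $\delta G_1$ and $\delta G_2$, evaluated along the solutions, satisfy the bound claimed in the lemma. It remains to note that $B(t) = G_1(t) - G_1(t') + \int_{t'}^t G_2$. \qed
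\\

Let $(\varphi_j, J_j)$ be the angle and the action at the beginning of $[t_j, t_{j+1}]$, and let $T_j$, $A_j$, $B_j$ be the corresponding quantities from the lemma. The angle at the end of this interval is
\begin{equation} \label{wj}
w_j = \varphi_j + T_j J_j + A_j.
\end{equation}
It is a real number and is not reduced modulo two. We also put $w_{-1} = J_{-1} = v_0$, $T_{-1} = l_{-1} = 1$, and $\varphi_{-1} = A_{-1} = B_{-1} = 0$.

The position and the velocity are continuous at $t_j$, which gives the following transition rules. For $k \geq 1$,
\begin{equation} \label{choice}
\omega_k = i~~~{\rm if~and~only~if}~~~|S(w_{2k-1} + i - 1)| < f_i(t_{2k}).
\end{equation}
Put $\theta_{2k} = S(w_{2k-1} + \omega_k - 1)$ for $k \geq 1$, and $\theta_{2k+1} = S(w_{2k})$ for $k \geq 0$. Put also $\theta_0 = S(x \, {\rm sign}\, \dot{x} + \omega_0 - 1)$, where $x$ and $\dot x$ are the coordinates of $z$, and $\theta_{-1} = 0$. Then
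\begin{equation} \label{Jj}
J_j = q_j (J_{j-1} + B_{j-1}) + b_j,~~~~q_j = l_j(t_j)/l_{j-1}(t_j),
\end{equation}
where, with $l = f_{\omega_k}$ and its derivative evaluated at $t_j$,
\[
\varphi_j = \theta_j/l,~~b_j = -\dot{l} \theta_j~~{\rm if}~j = 2k;~~~~~
\varphi_j = l \theta_j + \omega_k - 1,~~b_j = \dot{l} \theta_j~~{\rm if}~j = 2k+1.
\]
For a fixed itinerary, $\varphi_j$ and $b_j$ are thus bounded Lipschitz functions of $\theta_j$, $f(t_j)$, and $\dot{f}(t_j)$. Note that $J_{2k+1} = v_{k+1}$.

Suppose that $v_k > W$ for $0 \leq k < n$, where $W$ is large. Then $J_j, w_j \geq cW$ for $j < 2n$, and (\ref{wj}), (\ref{Jj}) imply that
\begin{equation} \label{ratio}
\ln \frac{w_j}{w_{j-1}} = g_j + O(1/W),~~~{\rm where}~~g_j = \ln \frac{q_j T_j}{T_{j-1}},~~~0 \leq j < 2n,
\end{equation}
\begin{equation} \label{speed}
\ln \frac{v_n}{v_0} = \sum_{k=0}^{n-1} Y_k(\omega_k) + O(n/W),~~~{\rm where}~~Y_k(i) = \ln \frac{f_i(t_{2k})}{f_i(t_{2k+1})}.
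\end{equation}

\section{The limiting process} \label{limpro}

Let us freeze the bar and the horizontal position of the particle. For each value of the action, the vertical motion has one ergodic invariant measure if the particle is away from the bar, and two if it is below or above the bar. Following \cite{FK}, we take the set of these measures as the state space. It is the product of the half-line $J > 0$ and a graph with two vertices, the entry and the exit. Two edges of length $s$, labeled $1$ and $2$, lead from the entry to the exit, and an edge of length $\alpha - s$ leads back.

The limiting process moves along the edges with unit speed, keeping $J$ constant. If it reaches the entry at time $t$, it chooses the edge $i$ with probability $f_i(t)$, and $J$ is multiplied by $f_i(t)$. At the exit, $J$ is divided by the current value of $f_i$. The branching rule is the flux rule of \cite{FK}: the two ergodic classes have weights $f_1$ and $f_2$, and the slow variable has the same velocity in both. Thus an itinerary $\omega = (\omega_0,...,\omega_{n-1})$ has the probability
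\[
\mathrm{P}_{f,\tau}(\omega) = \prod_{k=0}^{n-1} f_{\omega_k}(t_{2k}).
\]

Under $\mathrm{P}_{f,\tau}$, the variables $Y_k(\omega_k)$ are independent and bounded by $\ln R$. Their expectations are the values at $\tau + k\alpha$ of the integrand in (\ref{rate}). These integrands form a bounded subset of $C^1(\mathbb{T})$, and $\alpha$ is irrational. Hence the average of the first $n$ expectations tends to $\lambda(f)$, uniformly in $\tau$ and $f \in \mathcal{F}_R$. By the Hoeffding inequality, for each $\varepsilon > 0$ there is $c > 0$ such that
\begin{equation} \label{ld}
\mathrm{P}_{f,\tau} \Big( \Big|\sum_{k=0}^{n-1} Y_k(\omega_k) - \lambda(f) n \Big| > \varepsilon n \Big) \leq e^{-cn}
\end{equation}
for all sufficiently large $n$, uniformly in $\tau$ and $f \in \mathcal{F}_R$.

\section{A lemma on the growth of orbits} \label{growth}

The following lemma reduces the problem to an estimate on finite pieces of orbits. It applies to any invertible map $F$ that preserves a measure $m$ on a space $X$, and any measurable function $v \geq 0$ on $X$. As before, $v_k = v(F^k z)$. The hypothesis concerns only those pieces on which $v$ stays large, so nothing needs to be known about the dynamics at low speed.

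Fix $\beta_1, \beta_2 \in (0,1)$ with $\beta_1 < \beta_2^2$. Put $W_n = \exp(n^{\beta_1})$ and $V_n = \exp(n^{\beta_2})$. For $\lambda, \varepsilon > 0$, define
\[
\Gamma_n(\varepsilon) = \{z:~ v_0 \leq V_n,~~ v_k > W_n~{\rm for}~0 \leq k < n,~~ |\ln (v_n/v_0) - \lambda n| > \varepsilon n \}.
\]

\begin{lemma} \label{abs}
Suppose that $\lambda > 0$ and the following conditions hold:

(1) $m(v \leq V) < \infty$ for each $V$, and there is $K > 1$ such that $K^{-1} \leq (1 + v_1)/(1+v_0) \leq K$ for all $z$.

(2) For each $\varepsilon > 0$ there is $c > 0$ such that $m(\Gamma_n(\varepsilon)) \leq e^{-cn}$ for all sufficiently large $n$.

Let $E$ be the set of points for which $n^{-1} \ln v_n$ does not converge to $\lambda$. Then $m(E) < \infty$, and there is $c > 0$ such that $m(E \cap \{v \geq V\}) \leq V^{-c}$ for all sufficiently large $V$. Moreover, $\liminf_{n \rightarrow \infty} v_n < \infty$ almost everywhere on $E$.
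\end{lemma}
\proof
Let $E_0 \subseteq E$ be the set where $\liminf n^{-1} \ln v_n \leq 0$. It is invariant. First, we show that $m(E \setminus E_0) = 0$. Take $\beta' \in (\beta_1, \beta_2)$ and $i_n = \lfloor n^{\beta'} \rfloor$. By (2), the invariance of $m$, and the Borel-Cantelli lemma, for almost every $z$ and each rational $\varepsilon > 0$ we have $F^{i_n} z \notin \Gamma_n(\varepsilon)$ for all large $n$. If $z \notin E_0$ and $n$ is large, then $v_k > W_n$ for all $k \geq i_n$, while $v_{i_n} \leq V_n$ by (1). Hence $|\ln (v_{n + i_n}/v_{i_n}) - \lambda n| \leq \varepsilon n$. By (1), $\ln (v_{n + i_n}/v_{i_n}) = \ln v_n + O(i_n)$, and so $z \notin E$.

Next, let
\[
H_n = \{z:~ v_0 \leq V_n,~~v_k > W_{2n}~{\rm for}~0 \leq k < n \}.
\]
We claim that there is $c > 0$ such that, for all large $n$,
\begin{equation} \label{hn}
m(H_n \cap E_0) \leq e^{-cn}.
\end{equation}
By (2), the union of the sets $F^{-i} \Gamma_\ell(\lambda/2)$ over $\ell \geq n$ and $0 \leq i \leq \ell$ has exponentially small measure. So it suffices to show that, for $z \in H_n$ outside this union, $v_p \geq e^{\lambda p/4}$ for all $p \geq n$.

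We argue by induction on $p$. Let $i \in [0,p]$ be the smallest integer such that $v_k > W_p$ for $i \leq k < p$, and put $\ell = p - i$. If $i > 0$, then $v_{i-1} \leq W_p$, and there are two possibilities. If $i \leq n$, then $W_{2n} < v_{i-1} \leq W_p$, and so $p > 2n$. If $i > n$, then $e^{\lambda (i-1)/4} \leq W_p$ by the induction hypothesis, and so $i \leq p/2$, provided that $n$ is large. In both cases $\ell \geq \max(n, i, p/2)$ and $v_i \leq K(1 + W_p) \leq V_\ell$. If $i = 0$, then again $\ell \geq \max(n,i,p/2)$ and $v_i \leq V_\ell$. Since $W_p \geq W_\ell$ and $F^i z \notin \Gamma_\ell(\lambda/2)$, we obtain $v_p \geq v_i e^{\lambda \ell/2} \geq e^{\lambda p/4}$. This proves (\ref{hn}).

Now take a large $V$ and put
\[
n = \lceil (\ln 2V)^{1/\beta_2} \rceil,~~~~W = W_{2n},~~~~\ell = \lfloor \ln V/(2 \ln K) \rfloor.
\]
Then $\ln W = O((\ln V)^{\beta_1/\beta_2})$. Since $\beta_1/\beta_2 < \beta_2 < 1$, we have $K(1+W) \leq V_\ell$ and $\ell \leq n$. By (1), an orbit needs more than $\ell$ steps to pass from $\{v \geq V\}$ to $\{v \leq W\}$. Let
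\[
D = E_0 \cap \{v \leq W\},~~~~D^- = D \setminus \bigcup_{i=1}^\ell F^i D,~~~~D^+ = D \setminus \bigcup_{i=1}^\ell F^{-i} D.
\]
The set $D$ has finite measure, and $m(D^-) = m(D^+)$: both are equal to
\[
m\Big(\bigcup_{i=0}^\ell F^i D\Big) - m\Big(\bigcup_{i=0}^{\ell-1} F^i D\Big).
\]
Moreover, $F D^+ \subseteq H_\ell \cap E_0$, and therefore $m(D^-) \leq e^{-c\ell}$ by (\ref{hn}).

Let $z \in E_0$ and $V \leq v(z) \leq 2V$. Either $z \in H_n$, or there is a first $j < n$ with $v_j \leq W$. In the latter case, $j > \ell$ and $F^j z \in D^-$. Thus
\[
m(E_0 \cap \{V \leq v \leq 2V\}) \leq e^{-cn} + n e^{-c\ell} \leq V^{-c'}
\]
for some $c' > 0$. Summing over dyadic intervals, we get the desired bound, and $m(E) < \infty$ follows from (1). The last statement is the Poincar\'e recurrence theorem for $F$ restricted to $E_0$. \qed

\section{Acceleration in the fast-slow system}

\subsection{Finite time intervals}

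Let $\beta$ be as in (\ref{sigma}). Choose $\gamma > 0$ and $\beta_1, \beta_2 \in (0,1)$ such that $\beta (1 + 2\gamma) < \beta_1 < \beta_2^2$. For a large $n$, put
\[
d = 2n,~~~N = \lceil n^{1 + 2\gamma} \rceil,~~~\eta = n^{-2\gamma},~~~W = W_n,~~~r = W^{-1/2},~~~Q = (-r,r)^d.
\]
Note that $r$ decays faster than any power of $n$. We use the norm $|\xi| = \max_j |\xi_j|$ on $\mathbb{R}^d$. Given $z = (\tau, x, \dot{x})$, define
\[
h_\xi(t) = \sum_{j=0}^{d-1} \xi_j \psi(t - t_j),~~~~{\rm where}~~\psi(t) = \Big( \frac{\sin \pi N t}{N \sin \pi t} \Big)^2.
\]
The normalized Fej\'er kernel $\psi$ is a trigonometric polynomial of degree $N-1$. It satisfies $0 \leq \psi \leq \psi(0) = 1$, $\int_0^1 \psi \, dt = 1/N$, and $\psi(t) \leq (2N\|t\|)^{-2}$. By (\ref{dioph}), the points $t_0,...,t_{d-1}$ are at distance at least $c n^{-1-\gamma}$ from each other on $\mathbb{T}$. Consequently,
\begin{equation} \label{hxi}
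|h_\xi(t_j) - \xi_j| \leq C \eta |\xi|,~~~\int_0^1 |h_\xi| dt \leq 2 \eta |\xi|,~~~|h_\xi| \leq d |\xi|,~~~\|h_\xi\|_{C^3} \leq C d N^3 |\xi|.
\end{equation}

Let $f \in \mathcal{F}_R$ and $\omega \in \{1,2\}^n$. For large $n$, $f + h_\xi \in \mathcal{F}_{2R}$ whenever $\xi \in Q$. Let $Q_\omega$ be the set of $\xi \in Q$ such that, when the height of the bar is $f + h_\xi$, the first $n$ passages of the trajectory of $z$ avoid the ends of the bar and have the itinerary $\omega$, and $v_k > W$ for $0 \leq k < n$. The following theorem is the averaging principle in the form that we need.

\begin{theorem} \label{finite}
For all sufficiently large $n$ and all $f \in \mathcal{F}_R$, $z \in X$, $\omega \in \{1,2\}^n$,
\[
\frac{{\rm vol}(Q_\omega)}{{\rm vol}(Q)} \leq R \exp(C n^{1 - 2\gamma}) \, \mathrm{P}_{f,\tau}(\omega).
\]
\end{theorem}
\proof
We will use $w = (w_0,...,w_{d-1})$ as coordinates on $Q_\omega$. For $\xi \in Q_\omega$, the function $S$ is continuous at the points where it is evaluated in the definition of $\theta_1,...,\theta_{d-1}$. It follows from Lemma~\ref{adiab}, by induction on $j$, that $Q_\omega$ is open and the map $\xi \mapsto w(\xi)$ is locally Lipschitz. For two sufficiently close points, $\delta \theta_j = \delta w_{j-1}$, $j \geq 1$. For any two points of $Q_\omega$, $\delta \theta_0 = \delta \theta_{-1} = \delta w_{-1} = 0$.

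Once $\omega$ is fixed, the quantities $q_j$, $T_j$, and $g_j$ depend only on the motion of the bar, and so are defined for all $\xi \in Q$. Observe that $\ln q_j$ is a function of the height of the bar at time $t_j$. Let $\kappa_j$ be the derivative of this function at $f(t_j)$. It is one of the numbers $\pm 1/f_i(t_j)$, and so $1 \leq |\kappa_j| \leq R$. By (\ref{hxi}), for any two points of $Q$ we have $\delta \ln T_j = O(\eta |\delta \xi|)$ and
\begin{equation} \label{dg}
\delta g_j = \kappa_j \delta \xi_j + O(\eta |\delta \xi|).
\end{equation}

The derivatives of $w_j$ may be very large because of the instability of the trajectory. The next lemma shows that this instability acts only through the preceding angles, and therefore will not affect the Jacobian.

\begin{lemma} \label{diff}
For any two points of $Q_\omega$ and $0 \leq j < d$,
\[
|\delta \ln w_j - \kappa_j \delta \xi_j| \leq C \eta |\delta \xi| + C (|\delta w_{j-1}| + |\delta \theta_j| + |\delta \theta_{j-1}|).
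\]
\end{lemma}
\proof
By (\ref{Jj}), $\ln J_i = \ln v_0 + \ln q_0 + ... + \ln q_i + O(d/W)$. Hence $\delta \ln J_i = O(d^2 r)$, and the second part of Lemma~\ref{adiab} is applicable. Put $M = \|h_{\delta \xi}\|_{C^3} + |\delta \theta_j| + |\delta \theta_{j-1}|$. For $i \in \{j-1, j\}$, we have
\[
|\delta \varphi_i| + |\delta \ln T_i| + |\delta b_j| + |\delta \ln q_j| \leq CM,~~~~~|\delta A_i| + |\delta B_i| \leq C (M + |\delta \ln J_i|).
\]
Write (\ref{wj}) and (\ref{Jj}) as
\[
w_i = T_i J_i \Big(1 + \frac{\varphi_i + A_i}{T_i J_i}\Big),~~~~J_j = q_j J_{j-1} \Big(1 + \frac{B_{j-1} + b_j/q_j}{J_{j-1}}\Big).
\]
The numerators are bounded and the denominators are at least $cW$. Therefore,
\[
\delta \ln w_i = \delta \ln T_i + \delta \ln J_i + O\Big( \frac{M + |\delta \ln J_i|}{W} \Big),~~~i \in \{j-1, j\},
\]
\[
\delta \ln J_j = \delta \ln q_j + \delta \ln J_{j-1} + O\Big( \frac{M + |\delta \ln J_{j-1}|}{W} \Big).
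\]
The first relation with $i = j-1$, together with the second, shows that $|\delta \ln J_{j-1}|$ and $|\delta \ln J_j|$ are at most $C(M + |\delta \ln w_{j-1}|)$. Combining the three relations, we get
\[
\delta \ln w_j = \delta \ln w_{j-1} + \delta g_j + O\Big( \frac{M + |\delta \ln w_{j-1}|}{W} \Big).
\]
Since $|\delta \ln w_{j-1}| \leq |\delta w_{j-1}|$ and $\|h_{\delta \xi}\|_{C^3}/W \leq \eta |\delta \xi|$, the lemma follows from (\ref{dg}). \qed
\\

If two points of $Q_\omega$ have the same $w$, then they have the same $\theta_j$ for all $j$. Lemma~\ref{diff} then gives $|\delta \xi| \leq C \eta |\delta \xi|$, that is, $\delta \xi = 0$. Thus $w$ is injective on $Q_\omega$.

By the Rademacher theorem, $w$ is differentiable almost everywhere. At a point of differentiability, let $\Lambda_j$ be the differential of $\ln w_j$. Apply Lemma~\ref{diff} to the points $\xi$ and $\xi + ta$, and let $t \rightarrow 0$. We obtain
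\[
|\Lambda_j(a) - \kappa_j a_j| \leq C \eta |a|~~~~{\rm whenever}~~\Lambda_0(a) = ... = \Lambda_{j-1}(a) = 0.
\]
By the Hahn-Banach theorem, there is a linear form $\Lambda'_j$ on $\mathbb{R}^d$, of norm at most $C\eta$, that coincides with $\Lambda_j(a) - \kappa_j a_j$ on this subspace. The form $\Lambda_j(a) - \kappa_j a_j - \Lambda'_j(a)$ is then a linear combination of $\Lambda_0,...,\Lambda_{j-1}$. So the matrix with the rows $\Lambda_j$ has the same determinant as the matrix with the rows $\kappa_j a_j + \Lambda'_j(a)$. After we divide the rows of the latter by $\kappa_j$, it differs from the identity by an operator of norm at most $C \eta$, and all its eigenvalues are within $C\eta$ of one. Hence
\begin{equation} \label{jac}
\Big| \det \frac{\partial w}{\partial \xi} \Big| \geq (1 - C\eta)^d \prod_{j=0}^{d-1} |\kappa_j| w_j~~~~{\rm almost~everywhere~on}~Q_\omega.
\end{equation}

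It remains to estimate the image. By (\ref{ratio}), (\ref{dg}), and (\ref{choice}), the set $w(Q_\omega)$ is contained in the set $\Pi$ defined by
\[
w_j \geq cW,~~~~\Big| \ln \frac{w_j}{w_{j-1}} - g_j|_{\xi = 0} \Big| \leq (1 + C\eta) |\kappa_j| r,~~~~0 \leq j < d,
\]
\[
|S(w_{2k-1} + \omega_k - 1)| \leq f_{\omega_k}(t_{2k}) + dr,~~~~1 \leq k < n.
\]
Put $p_{2k-1} = f_{\omega_k}(t_{2k})$ for $1 \leq k < n$, and $p_j = 1$ for the other $j$. Given $w_0,...,w_{j-1}$, the variable $w_j$ is confined to an interval $[w', w'']$ with $w' \geq cW$ and $\ln (w''/w') \leq 2(1 + C\eta)|\kappa_j| r$. It is also confined to a $2$-periodic set of density at most $p_j + dr$. Summing over the periods, we see that the integral of $dw_j/w_j$ over the intersection does not exceed
\[
(p_j + dr) \ln \frac{w''}{w'} + \frac{2}{w'} \leq 2r |\kappa_j| p_j (1 + C\eta),
\]
where we used that $1/W = r^2$ and $p_j \geq 1/R$. We now apply (\ref{jac}) and the change of variables formula for injective locally Lipschitz maps, and integrate successively in $w_{d-1},...,w_0$:
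\[
(1 - C\eta)^d \, {\rm vol}(Q_\omega) \prod_{j} |\kappa_j| \leq \int_\Pi \prod_{j} \frac{dw_j}{w_j} \leq (1 + C\eta)^d (2r)^d \prod_{j} |\kappa_j| p_j.
\]
Since $\prod_j p_j = \mathrm{P}_{f,\tau}(\omega)/f_{\omega_0}(\tau) \leq R \, \mathrm{P}_{f,\tau}(\omega)$ and $d\eta = 2n^{1-2\gamma}$, the theorem is proved. \qed

\subsection{The infinite time interval}

We can now prove the main result. Recall that $m(X) = \infty$.

\begin{theorem} \label{main}
Suppose that $u$ is non-resonant, $f^0 \in C^3(\mathbb{T})$, and (\ref{sigma}) holds. Then, for $\nu$-almost every $f$ with $0 < f < 1$, we have $\lambda(f) > 0$, and the set $E \subseteq X$ of initial conditions for which (\ref{rate}) fails has finite measure. Moreover, there is $c = c(f) > 0$ such that
\[
m(E \cap \{v \geq V\}) \leq V^{-c}
\]
for all sufficiently large $V$, and almost every trajectory with $v(t) \rightarrow \infty$ satisfies (\ref{rate}).
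\end{theorem}
\proof
The number $s$ is not an integer, and the first Fourier coefficient of $f$ is almost surely non-zero. Hence $f(t+s) \not\equiv f(t)$ and $\lambda(f) > 0$ almost surely. On $[t_{2k}, t_{2k+2}]$, the quantity $1 + v(t)$ is comparable to $1 + v_k$. Thus (\ref{rate}) is equivalent to $n^{-1} \ln v_n \rightarrow \lambda(f)$. Condition (1) of Lemma~\ref{abs} was verified in Section~\ref{fssy}, and it remains to verify condition (2).

Fix $R$ and $\varepsilon$. Let $\Gamma^f_n(\varepsilon)$ be the set defined in Section~\ref{growth} for the billiard with the bar at the height $f$, with $\lambda = \lambda(f)$. For $z \in X$, put
\[
\mathcal{B} = \{f \in \mathcal{F}_R:~ z \in \Gamma^f_n(\varepsilon)\}.
\]
For $\xi \in Q$, the polynomial $h_\xi$ has degree less than $N$, and its coefficients are at most $2dr$ in absolute value. By (\ref{sigma}), the sum in (\ref{quasi}) is at most $C N d r \exp(N^\beta)$. This tends to zero, since $\beta(1 + 2\gamma) < \beta_1$. Averaging (\ref{quasi}) over $\xi \in Q$, we obtain, for large $n$,
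\begin{equation} \label{aver}
\nu(\mathcal{B}) \leq 2 \int \frac{{\rm vol}\{\xi \in Q:~ f + h_\xi \in \mathcal{B}\}}{{\rm vol}(Q)} \, \nu(df).
\end{equation}

By (\ref{hxi}), only $f \in \mathcal{F}_{2R}$ contribute to this integral. Replacing $f + h_\xi$ by $f$ changes $\lambda$ and each $Y_k$ by $O(dr)$. Therefore, by (\ref{speed}), if $f + h_\xi \in \mathcal{B}$, then $\xi \in Q_\omega$ for some $\omega$ such that
\[
\Big|\sum_{k=0}^{n-1} Y_k(\omega_k) - \lambda(f) n \Big| > \varepsilon n/2,
\]
where $Y_k$ are computed for $f$. Summing the bound of Theorem~\ref{finite} over these $\omega$ and using (\ref{ld}), both with $2R$ instead of $R$, we see that the integrand in (\ref{aver}) is at most $2R\exp(C n^{1-2\gamma} - cn)$. Thus there is $c_1 > 0$ such that $\nu(\mathcal{B}) \leq e^{-c_1 n}$ for all large $n$, uniformly in $z$.

Since $m(v \leq V_n) = 2V_n$, the Fubini theorem gives
\[
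\int_{\mathcal{F}_R} m(\Gamma^f_n(\varepsilon)) \, \nu(df) \leq 2 \exp(n^{\beta_2} - c_1 n).
\]
By the Chebyshev inequality and the Borel-Cantelli lemma, for $\nu$-almost every $f \in \mathcal{F}_R$ we have $m(\Gamma^f_n(\varepsilon)) \leq e^{-c_1 n/2}$ for all sufficiently large $n$. Letting $R$ and $1/\varepsilon$ run over the integers, we obtain condition (2) for $\nu$-almost every $f$ with $0 < f < 1$. \qed
\\

Since $f^0$ is arbitrary, the admissible $f$ for which the conclusion holds are prevalent, in the sense of \cite{HSY}, in each of the spaces $C^k(\mathbb{T})$, $3 \leq k \leq \infty$. In particular, they are dense among the functions with values in $(0,1)$. By the Fatou lemma, the mean energy of any ensemble that is not concentrated on $E$ grows exponentially, with an exponent at least $2\lambda/\alpha$. The exact exponent of the mean energy, which is the quantity computed for the random model in \cite{STR}, depends on exponentially rare itineraries and is not determined by our theorem.

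\end{document}
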